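\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title{Asymptotic games and coarse Lipschitz embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\ku}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{{\left|\kern-0.25ex\left|\kern-0.25ex\left| #1
  \right|\kern-0.25ex\right|\kern-0.25ex\right|}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\subjclass[2020]{Primary: 46B80, Secondary: 46B06, 46B85}

\keywords{Asymptotic games, weakly null trees, coarse Lipschitz embeddings,
asymptotic $\ell_p$ spaces.}

\begin{abstract}
We prove an asymptotic version of Ribe's theorem. If $X$ coarse Lipschitz
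embeds with distortion $D$ into a Banach space $Y$ with Rolewicz's property
$(\beta)$, then every asymptotic space of $X$, in the sense of Maurey, Milman
and Tomczak-Jaegermann, embeds linearly into an asymptotic space of $Y$ with
distortion arbitrarily close to $D$. It follows that, for $1<p<\infty$, the
class of reflexive asymptotic $\ell_p$ spaces is stable under coarse Lipschitz
embeddings. The proof transfers strategies in asymptotic games from $X$ to $Y$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Much of the nonlinear theory of Banach spaces is concerned with the following
question. If $X$ embeds into $Y$ by a map that is bi-Lipschitz for large
distances, which part of the linear structure of $Y$ does $X$ inherit? For local
structure the answer is M. Ribe's theorem \cite{ribe,hm}: $X$ is crudely finitely
representable in $Y$. The counterpart at infinity of local structure is the
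{\em asymptotic structure} of B. Maurey, V. Milman and N. Tomczak-Jaegermann
\cite{mmt}. It consists of the finite-dimensional spaces that one player can
produce, vector by vector, while an opponent confines each vector to a subspace
of finite codimension. Several properties of this structure are known to be
metric invariants, but, as F. Baudier and G. Lancien stress in the introduction
of \cite{bl}, an asymptotic analogue of Ribe's theorem has been missing. Some
hypothesis on $Y$ is needed, since every separable space Lipschitz embeds into
$c_0$ \cite{aharoni}.

The known results for embeddings are of two kinds. The first are qualitative.
Baudier, N. Kalton and Lancien \cite{bkl} showed that if $Y$ can be renormed with
property $(\beta)$, then so can $X$. This class contains all superreflexive
spaces and all $\ell_p$ sums of finite-dimensional spaces, $1<p<\infty$. The
second are quantitative, but concern sequences and arrays rather than trees.
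Kalton and N. L. Randrianarivony \cite{kr} obtained upper estimates for spreading
models, Kalton \cite{kalton} obtained lower estimates, and the upper estimates
are extended to asymptotic models in \cite{bl}. Sharp upper estimates for trees
are known to pass through coarse Lipschitz {\em equivalences} \cite{gkl,cfl}, but
the proofs use the Gorelik principle and so require surjectivity.

The gap between arrays and trees is seen most clearly for asymptotic $\ell_p$
spaces. Baudier, Lancien, P. Motakis and T. Schlumprecht \cite{blms} proved that
the class of reflexive asymptotic $c_0$ spaces is stable even under coarse
embeddings. Their proof rests on the fact that, for $c_0$, arrays determine the
behaviour of trees. For $\ell_p$ this is false \cite{agm,agmm}, and the stability
of reflexive asymptotic $\ell_p$ spaces under coarse Lipschitz embeddings has, to
our knowledge, remained open for every $1<p<\infty$.

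Our main result, Theorem \ref{main}, is an asymptotic Ribe theorem for all
targets with property $(\beta)$. Every asymptotic space of $X$ is realised, with
arbitrarily small loss in the distortion, by disjointly supported vectors in an
asymptotic space of $Y$. This settles the problem for asymptotic $\ell_p$ spaces,
Theorem \ref{lp}, and shows more generally that upper and lower asymptotic
estimates pass from $Y$ to $X$ with the same exponents, Corollary
\ref{estimates}.

The plan of the proof resembles C. Rosendal's proof of determinacy for analytic
infinite asymptotic games \cite{rosendal}. There one first selects a sequence of
vectors that is allowed to depend on the entire play of the opponent. Ramsey
theory and compactness then make each vector depend, up to a small error, only on
the moves already made, and the selection becomes a strategy. We stabilise
increments of the embedding along a weakly null tree. Since our games
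are finite, iterated ultrafilter limits can replace Silver's theorem, and weak
compactness replaces the compactness of finite-dimensional spheres. Weak limits
have been used in a related way in \cite{kr,bkl}. The price of weak compactness
is that the increments may keep a substantial dependence on the wrong moves. We
remove it by a suitable choice of the point at which the increments are taken.
That construction, Proposition \ref{base}, is the main new ingredient.

Section \ref{theory} contains the proof, Section \ref{applications} the
applications, and Section \ref{infinite} some remarks on the limits of the
theorem.

\section{Theory}\label{theory}

\subsection{Asymptotic games}
The spaces $X$, $Y$ and $Z$ of the games below are real, separable and
infinite-dimensional Banach spaces. In the {\em asymptotic game} of length $k$
on $Z$, player I plays closed subspaces $Z_i$ of finite codimension and player II
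answers with normalised vectors:
$$
\begin{array}{ccccccccc}
{\bf I} & Z_1 & & Z_2 & & \ldots & Z_k & \\
{\bf II} & & z_1\in Z_1 & & z_2\in Z_2 & \ldots & & z_k\in Z_k
\end{array}
$$
A normalised basis $(e_i)_{i=1}^k$ of a $k$-dimensional space belongs to
$\{Z\}_k$ if, for every $\eps>0$, II has a strategy to make $(z_i)$
$(1+\eps)$-equivalent to $(e_i)$. Such a basis is monotone, and its span is
called an {\em asymptotic space} of $Z$.

We say that $Z$ has an {\em upper $\ell_p$ estimate}, resp. a {\em lower $\ell_q$
estimate}, with constant $K$ if for all $k$, all $(e_i)\in\{Z\}_k$ and all
scalars,
$$
\Big\|\sum s_ie_i\Big\|\leq K\Big(\sum|s_i|^p\Big)^{1/p},\qquad\text{resp.}\qquad
\Big(\sum|s_i|^q\Big)^{1/q}\leq K\Big\|\sum s_ie_i\Big\|.
$$
If both hold with $p=q$, then $Z$ is {\em asymptotic $\ell_p$}.

A map $f\colon X\to Y$ is a {\em coarse Lipschitz embedding with distortion $D$}
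if, after multiplying $f$ by a scalar, there is $\kappa\geq0$ such that
\begin{equation}\label{cl}
\|x-x'\|-\kappa\leq\|f(x)-f(x')\|\leq D\|x-x'\|+\kappa\qquad(x,x'\in X).
\end{equation}
A uniform homeomorphism and its inverse are both of this kind.

We use property $(\beta)$ only through the following known facts.

\begin{prop}\label{known}
{\rm (a)} $Z$ has an equivalent norm with property $(\beta)$ if and only if it is
reflexive and has an upper $\ell_p$ and a lower $\ell_q$ estimate for some
$1<p\leq q<\infty$.

{\rm (b)} If $Y$ has an equivalent norm with property $(\beta)$ and $X$ coarse
Lipschitz embeds into $Y$, then $X$ has such a norm too.
\end{prop}

Indeed, by \cite{dklr}, $Z$ has such a norm exactly when it is reflexive and $Z$
and $Z^*$ have Szlenk index at most $\omega$. For reflexive $Z$, the two
conditions on the Szlenk index are equivalent to the two estimates
\cite{kos,os06}. Part (b) is \cite[Theorem 4.3]{bkl}; see also \cite{dklr}.

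\begin{thm}\label{main}
Suppose that $Y$ has an equivalent norm with property $(\beta)$ and that $X$
coarse Lipschitz embeds into $Y$ with distortion $D$. Let $(e_i)\in\{X\}_k$ and
$\eps>0$. Then there are $m\leq 2k-1$, a basis $(y_j)\in\{Y\}_m$ and vectors
$w_1,\ldots,w_k$ in its span such that, for all scalars,
$$
(1-\eps)\Big\|\sum_{i=1}^k s_ie_i\Big\|\leq\Big\|\sum_{i=1}^k s_iw_i\Big\|
\leq(D+\eps)\Big\|\sum_{i=1}^k s_ie_i\Big\|.
$$
Moreover, the $w_i$ are disjointly supported with respect to $(y_j)$ and each has
at most two non-zero coordinates.
\end{thm}

The proof occupies the rest of this section.

\subsection{Stabilisation}\label{stabilisation}
Let $\Lambda$ be the set of closed subspaces of finite codimension in $X$. Fix an
ultrafilter $\ku U$ on $\Lambda$ containing all the sets
$\{\lambda:\lambda\subseteq\lambda_0\}$, and a free ultrafilter on
$\N=\{1,2,\ldots\}$. Limits over $\Lambda$ and $\N$ are taken along these.

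Let $V$ be a linearly ordered set, to be thought of as indexing moves of I, and
let $Z$ be reflexive. We denote by $\ku B(Z)$ the space of bounded functions
$\phi(r,\lambda)$ from $\N\times\Lambda^V$ to $Z$ that depend on only finitely
many coordinates of $\lambda$. If these are among $v_1<\ldots<v_l$, put
$$
\tn{\phi}=\lim_r\lim_{\lambda_{v_1}}\cdots\lim_{\lambda_{v_l}}\|\phi(r,\lambda)\|.
$$
This is a seminorm. If $J$ is an initial segment of $V$ and $v_j,\ldots,v_l$ are
the listed coordinates outside $J$, put
$$
E_J\phi=\text{weak-}\!\lim_{\lambda_{v_j}}\cdots\,
\text{weak-}\!\lim_{\lambda_{v_l}}\phi.
$$
Neither definition is affected by listing superfluous coordinates. The maps $E_J$
are linear and $E_JE_{J'}=E_{J\cap J'}$. Also $\tn{E_J\phi}\leq\tn\phi$, since
the norm is weakly lower semicontinuous.

The next lemma is the step in which stabilised functions become a strategy.

\begin{lemma}\label{strategy}
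Let $J_0\subseteq\ldots\subseteq J_m$ be initial segments of $V$ and let
$\phi_1,\ldots,\phi_m\in\ku B(Z)$ satisfy $E_{J_j}\phi_j=\phi_j$,
$E_{J_{j-1}}\phi_j=0$ and $\tn{\phi_j}=1$. Then $(\phi_j)$, with the norm
$\tn\cdot$ on its span, belongs to $\{Z\}_m$.
\end{lemma}

\begin{proof}
Applying $E_{J_j}-E_{J_{j-1}}$ gives $|s_j|\leq2\tn{\sum s_i\phi_i}$, so we do
have a basis of a normed space. List finitely many coordinates on which all the
$\phi_j$ depend. Let $\mu_0$ consist of $r$ and the listed coordinates in $J_0$,
and let $\mu_j$ consist of those in $J_j\setminus J_{j-1}$. Let $\ku U_j$ be the
product ultrafilter that computes the iterated limit in $\mu_j$.

Given $\delta>0$, call $(\mu_0,\ldots,\mu_m)$ {\em good} if for all scalars
$$
(1-\delta)\tn{\sum s_j\phi_j}\leq\Big\|\sum s_j\phi_j(\mu_0,\ldots,\mu_j)\Big\|
\leq(1+\delta)\tn{\sum s_j\phi_j}.
$$
Call a shorter tuple $(\mu_0,\ldots,\mu_{j-1})$ good if $\ku U_j$-almost every
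$\mu_j$ extends it to a good tuple. It suffices to test the inequalities, with
$\delta/2$, on a finite net of scalars, so the empty tuple is good.

II starts by choosing a good $\mu_0$. Suppose $(\mu_0,\ldots,\mu_{j-1})$ is good
and I plays $Z_j$. The vector $\phi_j(\mu_0,\ldots,\mu_j)$ tends weakly to $0$
along $\ku U_j$, so its distance to $Z_j$ tends to $0$. Thus II can choose
$\mu_j$ such that the tuple stays good and this distance is less than $\delta$.
The vector has norm within $\delta$ of $1$, so II can play a normalised
$z_j\in Z_j$ within $3\delta$ of it. For $\delta$ small, the outcome is
$(1+\eps)$-equivalent to $(\phi_j)$.
\end{proof}

Suppose $Y$ is reflexive and has a lower $\ell_q$ estimate with constant $K$. Let
$\phi\in\ku B(Y)$ and let $J_0\subseteq\ldots\subseteq J_M$ be initial segments.
We may apply the lemma to those of the functions $(E_{J_j}-E_{J_{j-1}})\phi$
whose seminorm is not zero. Their sum has seminorm at most $2\tn\phi$, so by
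H\"older's inequality
\begin{equation}\label{few}
\frac1M\sum_{j=1}^M\tn{(E_{J_j}-E_{J_{j-1}})\phi}\leq2KM^{-1/q}\tn\phi.
\end{equation}

\subsection{Linearisation}
We need a form of Ribe's theorem that records where the linear map comes from.
The averaging argument is that of Bourgain's discretisation theorem
\cite{bourgain,gns}.

\begin{lemma}\label{linear}
Let $\|\cdot\|_E$ be a norm on $\R^k$, with unit vectors $u_1,\ldots,u_k$, and let
$D\geq1$, $\eps>0$. There is $N$ with the following property. Suppose $G$ maps
$\{0,\ldots,N\}^k$ into a seminormed space and
$$
\|g-g'\|_E\leq\|G(g)-G(g')\|\leq D\|g-g'\|_E.
$$
Then there are $z_i\in{\rm conv}\{G(g+u_i)-G(g):g,\,g+u_i\in\{0,\ldots,N\}^k\}$
such that
$$
(1-\eps)\|s\|_E\leq\Big\|\sum s_iz_i\Big\|\leq(D+\eps)\|s\|_E\qquad(s\in\R^k).
$$
\end{lemma}

\begin{proof}
It suffices to treat maps defined on all of $\Z^k$. For if $G_N$ were
counterexamples on the cubes $\{-N,\ldots,N\}^k$, with $G_N(0)=0$, their
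ultraproduct would be defined on $\Z^k$. Finite convex combinations that work for
it with $\eps/2$ would then work for some $G_N$ with $\eps$.

So let $G$ be defined on $\Z^k$. Fix $\delta>0$, a finite set
$W\subseteq\Z^k\setminus\{0\}$ and an invariant mean $\mathfrak m$ on $\Z^k$. For
a function $H$ on $\Z^k$ and a finitely supported probability measure $\mu$,
write $H_\mu(g)=\sum_u\mu(u)H(g+u)$ and $\partial_vH(g)=H(g+v)-H(g)$. Choose
$\mu$ such that
$$
\Phi(\mu)=\sum_{v\in W}\mathfrak m\big(\|\partial_vG_\mu\|\big)
$$
exceeds its infimum by less than $\delta$. As $\|G_\mu-G\|$ is bounded by some
$R$, we have for all $g$, $v$ and $l$
$$
\frac1l\sum_{j=0}^{l-1}\|\partial_vG_\mu(g+jv)\|\geq\|v\|_E-\frac{2R}l.
$$
Let $\nu$ be the uniform measure on a large cube. For bounded $H$, the function
$H_\nu$ is then almost invariant under any prescribed finite set of translations.
Hence, if the cube is large enough, we have for all $g$ and all $v\in W$
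$$
\|\partial_vG_\mu\|_\nu(g)\geq\|v\|_E-\delta,\qquad
\Big\|\partial_vG_{\mu*\nu}(g)-\sum_iv_i\,\partial_{u_i}G_{\mu*\nu}(g)\Big\|\leq\delta.
$$
The functions $\|\partial_vG_\mu\|_\nu-\|\partial_vG_{\mu*\nu}\|$ are
non-negative, and their sum over $v\in W$ has mean
$\Phi(\mu)-\Phi(\mu*\nu)<\delta$. So there is a point $g$ at which all of them
are less than $\delta$. Putting $z_i=\partial_{u_i}G_{\mu*\nu}(g)$, we get
$$
\|v\|_E-3\delta\leq\Big\|\sum v_iz_i\Big\|\leq D\|v\|_E+\delta\qquad(v\in W).
$$
Since $\|z_i\|\leq D\|u_i\|_E$, the conclusion follows when the directions of $W$
are sufficiently dense and $\delta$ is sufficiently small.
\end{proof}

\subsection{Absorption}
Fix $1<p<\infty$. We write $\one_v$ for the indicator function of a point $v$. A
permutation $\pi$ of a set acts on functions by $(\pi x)(\pi v)=x(v)$.

Let $A$ be a finite linearly ordered set. We order $\Z^A$ lexicographically, the
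coordinates with larger index being the more significant. For $b\in A$, define
$$
\pi_b(z)=\begin{cases}
z-\one_b&\text{if }z_{b'}=0\text{ for all }b'>b,\\
z&\text{otherwise.}
\end{cases}
$$
This map translates an interval of $\Z^A$ onto itself and fixes everything else,
so it is an order automorphism.

The next lemma produces a single vector that absorbs any one of several point
masses, up to an order automorphism. Slowly varying coefficients are a familiar
way of making a shift almost invisible; compare \cite{gowers}. What matters here
is that the bound does not depend on $A$.

\begin{lemma}\label{absorb}
For $m\geq1$ and $\delta>0$ there is $R(m,\delta)$ with the following property.
Whenever $B\subseteq A$, $|B|\leq m$ and $|\beta_b|\leq m$ for $b\in B$, there is
a finitely supported $\gamma\colon\Z^A\to\R$ such that $\gamma(0)=0$,
$\|\gamma\|_p\leq R(m,\delta)$ and
$$
\|\pi_b(\gamma+\beta_b\one_0)-\gamma\|_p\leq\delta\qquad(b\in B).
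$$
\end{lemma}

\begin{proof}
List $B$ as $b_1<b_2<\ldots$ and put $\gamma_0=0$. We construct $\gamma_j$,
supported on the subgroup generated by $\one_{b_1},\ldots,\one_{b_j}$, that works
for $b_1,\ldots,b_j$. Suppose $\gamma_{j-1}$ is given and
$\|\gamma_{j-1}\|_p\leq R_{j-1}$. Let $S$ be translation by $\one_{b_j}$, let
$w=\gamma_{j-1}+\beta_{b_j}\one_0$ and let $\theta(l)=\max(0,1-|l|/L)$, where $L$
is the least positive integer with $(2L)^{1/p}(R_{j-1}+m)/L\leq\delta$. Put
$$
\gamma_j=\sum_{l<0}\theta(l)S^lw+\sum_{l\geq0}\theta(l)S^l\gamma_{j-1}.
$$
The summands have disjoint supports, $\gamma_j(0)=0$, and
$\|\gamma_j\|_p\leq R_j:=(2L)^{1/p}(R_{j-1}+m)$. On the subgroup in question
$\pi_{b_j}$ acts as $S^{-1}$, so
$$
\pi_{b_j}(\gamma_j+\beta_{b_j}\one_0)
=\sum_{l<0}\theta(l+1)S^lw+\sum_{l\geq0}\theta(l+1)S^l\gamma_{j-1}.
$$
This differs from $\gamma_j$ by $2L$ disjointly supported terms of norm at most
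$(R_{j-1}+m)/L$, and hence by at most $\delta$. Finally, $\gamma_j-\gamma_{j-1}$
is supported where $z_{b_j}\neq0$, and this set is fixed pointwise by $\pi_{b_i}$
for $i<j$. So the earlier inequalities are unchanged. The $R_j$ depend only on
$m$ and $\delta$.
\end{proof}

\subsection{Construction of the base points}\label{construction}
We shall take increments of $f$ in the direction of one vector of a weakly null
tree, and we want them to depend only on a controlled range of moves. To prevent
an increment from being visible too early, we surround the vector by siblings
that absorb it together with its descendants. To prevent it from depending on
very late moves, we average along a line in its direction. These two devices
interfere, because the absorbing siblings depend on the position on the line. We
therefore use many lines, at very different scales, and let the siblings react to
a line only after that line has gone out of use.

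Fix $k\geq1$, $M\geq2$ and $n=M^k$. Let $\Sigma$ be the set of strings of length
at most $n$ in the letters $1,\ldots,M$. We call them {\em stages} and order them
lexicographically, a string preceding its extensions. Write $|\sigma|$ for the
length of $\sigma$ and $\sigma|c$ for its initial segment of length $c$. Write
$\tau\ll\sigma$ if $\sigma$ comes after $\tau$ and after all extensions of
$\tau$. Note that
\begin{equation}\label{length}
\text{if }|\sigma|\leq|\tau|,\text{ then either }\tau\ll\sigma\text{ or }\tau\geq\sigma.
\end{equation}

For $1\leq i\leq k$, the {\em intervals of rank $i$} are
$[jM^{k-i},(j+1)M^{k-i}]$, $0\leq j<M^i$. Let $T$ be the finite set of pairs
$t=([c,d],\sigma)$, where $[c,d]$ is an interval of some rank and $|\sigma|=c$.
We write $c(t)$, $d(t)$ and $\sigma(t)$ for these data. We make $T$ a forest as
follows. If $t$ has rank $i>1$, its parent is $([c',d'],\sigma(t)|c')$, where
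$[c',d']$ is the interval of rank $i-1$ containing $[c(t),d(t)]$. Finally, put
$$
\Gamma(t)=\{\tau\in\Sigma:\tau\text{ extends }\sigma(t)\text{ and }|\tau|=d(t)-1\},
$$
where a string counts as an extension of itself.

Given positive integers $(\rho_\sigma)_{\sigma\in\Sigma}$, let
$$
A_t=\prod_{\tau\in\Gamma(t)}\{1,\ldots,\rho_\tau\},\qquad A=\prod_{t\in T}A_t.
$$
So an element $a\in A$ has components $a_t\in A_t$ and coordinates $a_{t,\tau}$.

By a {\em staged forest} we mean a forest $V$ of height $k$, with a linear order
in which each vertex comes after its ancestors, and with a non-decreasing map
from $V$ to $\Sigma$ giving each vertex its stage. Automorphisms are to preserve
all of this structure. We write $V[v]$ for the set consisting of $v$ and its
descendants. For $x\in c_{00}(V)$, we write $x^\sigma$ and $x^{>\sigma}$ for the
restrictions of $x$ to the vertices of stage $\sigma$ and of stage $>\sigma$.

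\begin{prop}\label{base}
Let $0<\eta<1$. There are positive integers $\rho_\sigma$, a staged forest $V$
containing $T$ as a subforest, with each $t$ at stage $\sigma(t)$, and vectors
$x(a)\in c_{00}(V)$, $a\in A$, such that the following hold.
\begin{itemize}
\item[(i)] $\rho_\sigma\leq\eta\rho_\tau$ whenever $\tau<\sigma$, and
$\|x(a)^{>\sigma}\|_p\leq\eta\rho_\sigma$ for all $a$ and $\sigma$.
\item[(ii)] If $a'\in A$ is obtained from $a\in A$ by adding $l$ to the
coordinate $a_{t,\tau}$, then $x(a')-x(a)-l\one_t$ is supported on stages
$\sigma$ with $\tau\ll\sigma$.
\item[(iii)] For all $t\in T$ and $a\in A$ there is an automorphism $\pi$ of $V$,
fixing every vertex of stage $<\sigma(t)$, such that
$$
\big\|\pi x(a)-x(a)|_{V\setminus V[t]}\big\|_p\leq\eta.
$$
\end{itemize}
\end{prop}

\begin{proof}
We first choose the scales. Let $\delta=\eta/(|T|(1+|\Sigma|))$. For an integer
$\rho\geq1$, put $m(\rho)=|\Sigma|\rho^{|\Sigma|}$ and $\Psi_{k+1}(\rho)=0$, and
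define for $i=k,\ldots,1$
\begin{align*}
\delta_i(\rho)&=\delta\big/\big(1+|T|\Psi_{i+1}(\rho)\big),\\
\Psi_i(\rho)&=R(m(\rho),\delta)+R(m(\rho),\delta_i(\rho))\,|T|\Psi_{i+1}(\rho).
\end{align*}
Let $\Psi(\rho)=|T|\big(|\Sigma|\rho+\max_i\Psi_i(\rho)\big)$. Working backwards
from the last stage, choose positive integers $\rho_\sigma$ with
\begin{equation}\label{scales}
\sum_{\tau>\sigma}\big(\rho_\tau+\Psi(\rho_\tau)\big)\leq\eta\rho_\sigma.
\end{equation}
This gives the first half of (i). In particular, $(\rho_\sigma)$ is decreasing.

Next we define $V$. Fix linear orders on $T$ and on each $A_t$, and order
$\Z^{A_t}$ as in the preceding subsection. The vertices of $V$ are the sequences
$$
(t_1,z_1,\ldots,t_i,z_i),\qquad1\leq i\leq k,
$$
where $t_1\in T$ has rank $1$, each $t_{j+1}$ is a child of $t_j$, and
$z_j\in\Z^{A_{t_j}}$. The ancestors of a vertex are its initial segments, and its
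stage is $\sigma(t_i)$. We order $V$ first by stage and then lexicographically,
initial segments coming first. This is a staged forest. We identify $t_i\in T$
with the vertex $(t_1,0,\ldots,t_i,0)$.

For $t=t_i$, let $U_t$ be the set of vertices that begin with
$(t_1,0,\ldots,t_{i-1},0,t,z)$ for some $z$. Then $U_t$ is naturally
$\Z^{A_t}\times V[t]$, with $V[t]$ sitting at $z=0$ and the stage independent of
$z$. Accordingly, finitely supported functions $\gamma$ on $\Z^{A_t}$ and $y$ on
$V[t]$ give a function $\gamma\otimes y$ on $U_t$, and
$\|\gamma\otimes y\|_p=\|\gamma\|_p\|y\|_p$. For $b\in A_t$, let $\pi_{t,b}$ act
as $\pi_b\times{\rm id}$ on $U_t$ and as the identity elsewhere. It preserves
stages, ancestry and the lexicographic order, so it is an automorphism of $V$. It
moves no vertex of stage $<\sigma(t)$.

By downward induction on the rank $i$ of $t$, we construct vectors $C_t(a)$,
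supported on $U_t\setminus V[t]$, with the following properties.
\begin{itemize}
\item[(1)] $C_t(a)^\sigma=0$ if $|\sigma|\geq d(t)$, and
$\|C_t(a)^\sigma\|_p\leq\Psi_i(\rho_\sigma)$ for all $\sigma$.
\item[(2)] $C_t(a)^\sigma$ depends only on the coordinates $a_{u,\tau}$, $u\in T$,
with $\tau\ll\sigma$.
\item[(3)] Put $\alpha_t(a_t)=\sum_\tau a_{t,\tau}$ and $S_t(a)=\sum_uC_u(a)$,
where $u$ runs over the children of $t$ in $T$. Then
$$
\big\|\pi_{t,a_t}\big(C_t(a)+\alpha_t(a_t)\one_t+S_t(a)\big)-C_t(a)\big\|_p\leq\eta/|T|.
$$
\end{itemize}
Suppose this has been done for the children of $t$, if there are any. Then
$S_t(a)$ is supported on $V[t]$, at stages of length less than $d(t)$, and
$\|S_t(a)^\sigma\|_p\leq|T|\Psi_{i+1}(\rho_\sigma)$.

Every $\tau\in\Gamma(t)$ satisfies $\tau\geq\sigma(t)$. Hence both $|A_t|$ and
the values of $\alpha_t$ are at most $m(\rho_{\sigma(t)})$. Let $\gamma_t$ be
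given by Lemma \ref{absorb} for $B=A_t$, $\beta_b=\alpha_t(b)$ and precision
$\delta$. For $|\sigma|<d(t)$, put
$$
B(a_t,\sigma)=\{b\in A_t:b_\tau=a_{t,\tau}\text{ for all }\tau\in\Gamma(t)
\text{ with }\tau\ll\sigma\}.
$$
By \eqref{length}, the unrestricted coordinates all have $\tau\geq\sigma$, so
this set has at most $m(\rho_\sigma)$ elements. For each such $\sigma$ and each
set $B$ of this form, fix $\gamma_{t,\sigma,B}$ given by Lemma \ref{absorb} for
$B$, $\beta_b=1$ and precision $\delta_i(\rho_\sigma)$. Now define
$$
C_t(a)=\gamma_t\otimes\one_t+\sum_{|\sigma|<d(t)}
\gamma_{t,\sigma,B(a_t,\sigma)}\otimes S_t(a)^\sigma.
$$
This vanishes on $V[t]$, because all the functions $\gamma$ vanish at $0$. The
first term lives at stage $\sigma(t)$ and does not depend on $a$, and the term
indexed by $\sigma$ lives at stage $\sigma$. So (1) and (2) follow from the
definitions and the induction hypothesis. The vector to be estimated in (3) is
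$$
\big(\pi_{a_t}(\gamma_t+\alpha_t(a_t)\one_0)-\gamma_t\big)\otimes\one_t
+\sum_{|\sigma|<d(t)}\big(\pi_{a_t}(\gamma^\sigma+\one_0)-\gamma^\sigma\big)
\otimes S_t(a)^\sigma,
$$
where $\gamma^\sigma=\gamma_{t,\sigma,B(a_t,\sigma)}$. Since
$a_t\in B(a_t,\sigma)$, each term has norm at most $\delta$. This proves (3).

Finally, put
$$
x(a)=\sum_{t\in T}\big(\alpha_t(a_t)\one_t+C_t(a)\big).
$$
By (1), $\|x(a)^\sigma\|_p\leq\Psi(\rho_\sigma)$, so (i) follows from
\eqref{scales}. Property (ii) follows from (2).

For (iii), observe that the restriction of $x(a)$ to $U_u$ consists exactly of
the summands indexed by $u$ and by its descendants in $T$. Run through $t$ and
its descendants $u$ in $T$ in order of decreasing rank, and at each step erase
the part of the vector that lies on $V[u]$. When we reach $u$, what remains on
$U_u$ is $C_u(a)+\alpha_u(a_u)\one_u+S_u(a)$, and the erasure turns this into
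$C_u(a)$. By (3), the erasure differs by at most $\eta/|T|$ from applying
$\pi_{u,a_u}$. There are at most $|T|$ steps, and automorphisms are isometries of
$\ell_p(V)$. So the composition $\pi$ of the $\pi_{u,a_u}$ satisfies the required
inequality. As $\sigma(u)\geq\sigma(t)$ for each $u$, it fixes every vertex of
stage $<\sigma(t)$.
\end{proof}

\subsection{Transfer of strategies}
We now prove Theorem \ref{main}. Let $f$ satisfy \eqref{cl}. By Proposition
\ref{known}, $X$ and $Y$ are reflexive, and there are $p>1$, $q<\infty$ and $K$
such that $X$ has an upper $\ell_p$ estimate and $Y$ has a lower $\ell_q$
estimate, both with constant $K$.

A strategy for II in $X$ gives normalised vectors
$\xi(\lambda_1,\ldots,\lambda_i)\in\lambda_i$, for $i\leq k$ and
$\lambda_1,\ldots,\lambda_i\in\Lambda$, whose branches are as closely equivalent
to $(e_i)$ as we wish. It is therefore enough to prove the theorem with $(e_i)$
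replaced by the unit vector basis of $\R^k$ in the norm
$$
\|s\|_E=\lim_{\lambda_1}\cdots\lim_{\lambda_k}
\Big\|\sum_{i=1}^ks_i\xi(\lambda_1,\ldots,\lambda_i)\Big\|.
$$
Let $N$ be given by Lemma \ref{linear} for $\|\cdot\|_E$, $D$ and $\eps/2$. Let
$\eta>0$ be small. Below, $O(\eta)$ denotes a quantity bounded by $\eta$ times a
constant that depends only on $k$, $N$, $D$ and $K$. Choose $M\geq2$ with
$2KM^{-1/q}\leq\eta$, and take $\rho_\sigma$, $V$ and $x(a)$ from Proposition
\ref{base}. We use the notation of Subsection \ref{stabilisation} for this $V$.

If $v_1,\ldots,v_i=v$ is the path from a root to $v\in V$, put
$\xi_v(\lambda)=\xi(\lambda_{v_1},\ldots,\lambda_{v_i})$. This function depends
only on coordinates $\leq v$, and its weak limit in $\lambda_v$ is $0$. So Lemma
\ref{strategy} gives $\tn{\sum_vx(v)\xi_v}\leq K\|x\|_p$ for $x\in c_{00}(V)$.
Define $F\colon c_{00}(V)\to\ku B(Y)$ by
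$$
F(x)(r,\lambda)=\frac1rf\Big(r\sum_vx(v)\xi_v(\lambda)\Big).
$$
The limit in $r$ removes the constant $\kappa$ from \eqref{cl}. Thus
\begin{equation}\label{lip}
\tn{\sum_v(x-x')(v)\xi_v}\leq\tn{F(x)-F(x')}\leq D\tn{\sum_v(x-x')(v)\xi_v}
\leq DK\|x-x'\|_p.
\end{equation}
If $x$ is supported on an initial segment $J$, then $E_JF(x)=F(x)$, since $J$ is
closed under taking ancestors. Also,
\begin{equation}\label{invariance}
E_JF(\pi x)=E_JF(x)\quad\text{if $\pi$ is an automorphism fixing $J$ pointwise.}
\end{equation}
Indeed, $F(\pi x)$ is obtained from $F(x)$ by renaming the variables outside $J$
without changing their order.

We now make three independent random choices, each with the uniform distribution:
a point $a\in A$, a string $\omega$ of length $n$, and a chain
$I_1\supseteq\ldots\supseteq I_k$, where $I_i=[c_i,d_i]$ is an interval of rank
$i$. Put
$$
t_i=(I_i,\omega|c_i),\qquad\tau_i=\omega|(d_i-1),\qquad h=\rho_\omega.
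$$
Then $t_1,\ldots,t_k$ is a branch of $T$ and $\tau_i\in\Gamma(t_i)$. For
$0\leq c\leq n$, let $Q_c=E_J$, where $J$ is the set of vertices of stage
$<\omega|c$. These initial segments increase with $c$. The increments that we
study are
$$
\Delta_i(a)=\frac{F(x(a)+h\one_{t_i})-F(x(a))}h.
$$
They satisfy $\tn{\Delta_i(a)}\leq D$.

As $\tau_i$ is a proper initial segment of $\omega$, we have
$h\leq\eta\rho_{\tau_i}$, and every stage $\sigma$ with $\tau_i\ll\sigma$ is
later than $\omega$. Suppose $a'\in A$ is obtained from $a$ by adding integers
$l_i$ to the coordinates $a_{t_i,\tau_i}$. By (ii), the vector
$x(a')-x(a)-\sum l_i\one_{t_i}$ equals $x(a')^{>\omega}-x(a)^{>\omega}$. So, by
(i),
\begin{equation}\label{line}
\Big\|x(a')-x(a)-\sum_il_i\one_{t_i}\Big\|_p\leq2\eta h.
\end{equation}

\medskip
\noindent{\em Claim 1:} $\E\tn{Q_{c_i}\Delta_i(a)}=O(\eta)$.

\smallskip
Fix $\omega$ and the intervals, and write $t=t_i$. Let $a'$ be obtained from $a$
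by adding $h$ to $a_{t,\tau_i}$. With probability at least $1-\eta$ we have
$a'\in A$, and the remaining $a$ contribute at most $D\eta$. So assume $a'\in A$.
Let $\bar x(a)$ and $\bar x(a')$ be the restrictions of $x(a)$ and $x(a')$ to
$V\setminus V[t]$. Since $\sigma(t)=\omega|c_i$, it follows from (iii),
\eqref{invariance} and \eqref{lip} that
$$
\tn{Q_{c_i}F(x(a))-Q_{c_i}F(\bar x(a))}\leq DK\eta,
$$
and likewise for $a'$. By \eqref{line}, both $\|\bar x(a')-\bar x(a)\|_p$ and
$\|x(a')-x(a)-h\one_t\|_p$ are at most $2\eta h$. As $h\geq1$, we obtain
$\tn{Q_{c_i}\Delta_i(a)}\leq6DK\eta$.

\medskip
\noindent{\em Claim 2:} $\E\tn{\Delta_i(a)-Q_{d_i}\Delta_i(a)}=O(\eta)$.

\smallskip
This is a coarse differentiation argument in the spirit of \cite{bjlps}. We
condition on $I_i$ and $\tau=\tau_i$, which determine $t=t_i$. Let $J_0$ be the
set of vertices of stage $\leq\tau$. For $1\leq j\leq M$, let $J_j$ consist of
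$J_{j-1}$ and the vertices whose stage extends the string $\tau j$. These are
initial segments containing $t$. Put $P_j=E_{J_j}-E_{J_{j-1}}$ and
$$
y(a)=x(a)|_{J_M},\qquad\phi(a)=F(y(a)+\one_t)-F(y(a)).
$$
None of these objects depends on the remaining letters of $\omega$. Write $a+l$
for the result of adding $l$ to $a_{t,\tau}$. No stage $\sigma$ occurring in
$J_M$ satisfies $\tau\ll\sigma$, so (ii) gives the exact identity
\begin{equation}\label{exact}
y(a+l)=y(a)+l\one_t\qquad\text{whenever }a,\,a+l\in A.
\end{equation}

Fix $\omega$ extending $\tau j$. Then $Q_{d_i}=E_{J_{j-1}}$, and all vertices
outside $J_j$ have stage $>\omega$. By (i) and \eqref{lip}, replacing $x(a)$ by
$x(a)|_{J_j}$ changes $\Delta_i(a)$ by $O(\eta)$, and the resulting function is
fixed by $E_{J_j}$. Hence
$$
\tn{\Delta_i(a)-Q_{d_i}\Delta_i(a)}\leq\tn{P_j\Delta_i(a)}+O(\eta).
$$
Replacing $x(a)$ by $y(a)$ also changes $\Delta_i(a)$ by $O(\eta)$. If
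$a+h\in A$, then by \eqref{exact} the resulting function is
$\frac1h\sum_{l=0}^{h-1}\phi(a+l)$. The event $a+h\notin A$ has probability at
most $\eta$, and $a\mapsto a+l$ is injective. So, averaging over $a$ alone,
$$
\E_a\tn{\Delta_i(a)-Q_{d_i}\Delta_i(a)}\leq\E_a\tn{P_j\phi(a)}+O(\eta).
$$
The right hand side depends on $\omega$ only through the letter $j$, which is
uniformly distributed. By \eqref{few}, the average of $\tn{P_j\phi(a)}$ over $j$
is at most $D\eta$ for each $a$. This proves the claim.

\medskip
\noindent{\em Claim 3:} For $i<k$,
$\E\tn{(Q_{d_{i+1}}-Q_{c_{i+1}})\Delta_i(a)}\leq D\eta$.

\smallskip
Condition on $a$, $\omega$ and $I_i$. These determine $\Delta_i(a)$ and all the
$Q_c$, while $I_{i+1}$ is uniformly distributed among $M$ consecutive
subintervals of $I_i$. So the claim follows from \eqref{few}.

\medskip
We have $c_1\leq\ldots\leq c_k<d_k\leq\ldots\leq d_1$. Put
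$\Pi_k=Q_{d_k}-Q_{c_k}$ and, for $i<k$,
$$
\Pi_i=(Q_{c_{i+1}}-Q_{c_i})+(Q_{d_i}-Q_{d_{i+1}}).
$$
Then $1-\Pi_i=Q_{c_i}+(1-Q_{d_i})+(Q_{d_{i+1}}-Q_{c_{i+1}})$, where the last term
is omitted for $i=k$. By the three claims, we can fix $\omega$ and the intervals
so that the function
$$
{\rm err}(a)=\sum_{i=1}^k\tn{(1-\Pi_i)\Delta_i(a)}
$$
has average $O(\eta)$ over $A$.

For $g\in\{0,\ldots,N\}^k$, let $a^g$ be obtained from $a$ by adding $hg_i$ to
$a_{t_i,\tau_i}$ for each $i$. With probability at least $1-kN\eta\geq1/2$, all
the $a^g$ belong to $A$. Since each map $a\mapsto a^g$ is injective, we can fix
such an $a$ with $\sum_g{\rm err}(a^g)=O(\eta)$. Define
$$
G(g)=\frac1hF\Big(x(a)+h\sum_{i=1}^kg_i\one_{t_i}\Big).
$$
As $t_1<\ldots<t_k$ is a branch, $\tn{\sum s_i\xi_{t_i}}=\|s\|_E$. So by
\eqref{lip} the map $G$ satisfies the hypothesis of Lemma \ref{linear}. By
\eqref{line}, $G(g+u_i)-G(g)$ is within $O(\eta)$ of $\Delta_i(a^g)$, whence
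$$
\tn{(1-\Pi_i)\big(G(g+u_i)-G(g)\big)}=O(\eta)
$$
for all $g$ and $i$. The same bound holds for convex combinations of these
differences. Thus the functions $z_i$ given by Lemma \ref{linear} satisfy
$\tn{z_i-\Pi_iz_i}=O(\eta)$. Put $w_i=\Pi_iz_i$. If $\eta$ was chosen small
enough, then
$$
(1-\eps)\|s\|_E\leq\tn{\sum s_iw_i}\leq(D+\eps)\|s\|_E\qquad(s\in\R^k).
$$

Finally, consider the $2k-1$ functions
\begin{multline*}
(Q_{c_2}-Q_{c_1})z_1,\;\ldots,\;(Q_{c_k}-Q_{c_{k-1}})z_{k-1},\;(Q_{d_k}-Q_{c_k})z_k,\\
(Q_{d_{k-1}}-Q_{d_k})z_{k-1},\;\ldots,\;(Q_{d_1}-Q_{d_2})z_1.
\end{multline*}
Discard those of seminorm $0$ and normalise the others. By Lemma \ref{strategy},
they form a basis $(y_j)\in\{Y\}_m$ with $m\leq2k-1$. The $w_i$ are disjointly
supported in this basis, and each has at most two non-zero coordinates. This
finishes the proof of Theorem \ref{main}.\qed

\section{Applications}\label{applications}
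We begin with the direct analogue of Ribe's theorem. It follows by applying
Proposition \ref{known}(b), and then Theorem \ref{main} in both directions.

\begin{cor}
Let $X$ and $Y$ be uniformly homeomorphic, and suppose that one of them has an
equivalent norm with property $(\beta)$, as is the case if it is superreflexive.
Then there is $C$ such that every asymptotic space of either one is
$C$-isomorphic to a subspace of an asymptotic space of the other.
\end{cor}

Since the vectors $w_i$ are disjointly supported, we also retain estimates on the
bases.

\begin{cor}\label{estimates}
Suppose that $Y$ has an equivalent norm with property $(\beta)$ and that $X$
coarse Lipschitz embeds into $Y$ with distortion $D$. If $Y$ has an upper
$\ell_p$ estimate, resp. a lower $\ell_q$ estimate, with constant $K$, then $X$
has the same estimate with constant $3DK$.
\end{cor}

\begin{proof}
Let $(e_i)\in\{X\}_k$ and take $(y_j)$ and $(w_i)$ from Theorem \ref{main}. Then
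$1-\eps\leq\|w_i\|\leq D+\eps$. The basis $(y_j)$ is normalised and monotone, and
$w_i$ has at most two non-zero coordinates. So every $\ell_r$ norm of the
coordinates of $w_i$ lies between $\|w_i\|/2$ and $3\|w_i\|$. As the supports are
disjoint, the upper estimate in $Y$ gives
$$
(1-\eps)\Big\|\sum s_ie_i\Big\|\leq\Big\|\sum s_iw_i\Big\|
\leq3K(D+\eps)\Big(\sum|s_i|^p\Big)^{1/p},
$$
and the lower estimate gives
$$
\frac{1-\eps}2\Big(\sum|s_i|^q\Big)^{1/q}\leq K\Big\|\sum s_iw_i\Big\|
\leq K(D+\eps)\Big\|\sum s_ie_i\Big\|.
$$
Now let $\eps$ tend to $0$.
\end{proof}

\begin{thm}\label{lp}
Let $1<p<\infty$. A Banach space that coarse Lipschitz embeds into a reflexive
asymptotic $\ell_p$ space is itself reflexive and asymptotic $\ell_p$.
\end{thm}

\begin{proof}
By Proposition \ref{known}(a), the target has an equivalent norm with property
$(\beta)$. Reflexivity follows from Proposition \ref{known}(b), and the two
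estimates follow from Corollary \ref{estimates}.
\end{proof}

E. Odell, Schlumprecht and A. Zs\'ak \cite{osz} proved that every separable
reflexive asymptotic $\ell_p$ space embeds linearly into a reflexive space with
an asymptotic $\ell_p$ finite-dimensional decomposition. So we can also recover
coordinates from a nonlinear embedding.

\begin{cor}
Let $1<p<\infty$. If $X$ coarse Lipschitz embeds into an $\ell_p$ sum of
finite-dimensional spaces, then $X$ embeds linearly into a reflexive space with
an asymptotic $\ell_p$ finite-dimensional decomposition.
\end{cor}

\noindent{\bf Example:} For $1<p<\infty$, S. Argyros, A. Georgiou, A.
Manoussakis and Motakis \cite{agmm} constructed a reflexive space that has
$\ell_p$ as its unique asymptotic model but has no asymptotic $\ell_p$ subspace.
Its weakly null sequences and arrays thus satisfy the same estimates as those of
$\ell_p$. Nevertheless, by Theorem \ref{lp}, none of its infinite-dimensional
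subspaces coarse Lipschitz embeds into an $\ell_p$ sum of finite-dimensional
spaces, or into any other reflexive asymptotic $\ell_p$ space.

\section{Finite and infinite games}\label{infinite}
Theorem \ref{main} has no counterpart for the infinite asymptotic games of
\cite{os02,rosendal}, even for superreflexive spaces. W. B. Johnson, J.
Lindenstrauss and G. Schechtman \cite[Proposition 5.7]{jls} showed that a version
$\ku T^p$ of the $p$-convexified Tsirelson space is uniformly homeomorphic to
$\ku T^p\oplus\ell_p$. In the latter space, II can play an infinite sequence
equivalent to the unit vector basis of $\ell_p$, while $\ku T^p$ contains no copy
of $\ell_p$. Similarly, Kalton \cite{examples} showed that the existence of an
equivalent asymptotically uniformly smooth norm of power type $p$, which is the
infinite form of an upper $\ell_p$ estimate, is not preserved by uniform
homeomorphisms.

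There remains a question about the order of the moves. In our proof, $w_i$ is the
sum of an early vector and a late vector, and the late vectors appear in reverse
order. This has no effect on finite representability or on $\ell_p$ estimates. We
do not know whether the late vectors can be avoided, that is, whether every basis
in $\{X\}_k$ is equivalent to a basis in $\{Y\}_k$ with a constant independent of
$k$.

\end{document}
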